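\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage[a4paper,margin=1.2in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\bT}{\mathbf T}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

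\title[Rigidity of measures of maximal entropy]{Rigidity of measures of maximal entropy and of periodic points on complex projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ and $g$ be positive-entropy automorphisms of a complex projective surface with no common iterate. We prove that their measures of maximal entropy are mutually singular unless both are Kummer examples, and that their common periodic points are not Zariski dense unless they generate a Kummer group. Hence a non-elementary group of automorphisms with a Zariski dense set of finite orbits is a Kummer group. This removes the hypotheses on parabolic elements and on the field of definition from a theorem of Cantat and Dujardin. We also prove that a stationary measure of a non-elementary random walk can have maximal fiber entropy only for a Kummer group, which answers two questions of Cohen.
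\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and main results}

Let $X$ be a smooth complex projective surface. An automorphism $f$ of $X$ is \emph{loxodromic} if its topological entropy $\ln\lambda_f$ is positive. It then has a unique measure of maximal entropy
\[
m_f=T_f^+\wedge T_f^-,
\]
where $T_f^\pm$ are closed positive currents with $f^*T_f^\pm=\lambda_f^{\pm1}T_f^\pm$. This measure describes the distribution of the set $\Per(f)$ of periodic points \cite{C1,Du1}.

To what extent is $f$ determined by $m_f$, or by $\Per(f)$? There are two known sources of coincidences. First, $f$ and $g$ may \emph{share an iterate}, meaning that $f^k=g^l$ for some nonzero integers $k,l$. Second, all linear automorphisms of an abelian surface preserve Haar measure and permute the torsion points of a given order. Groups that come from an abelian surface by a finite quotient and blow-ups are called \emph{Kummer groups}, and $f$ is a \emph{Kummer example} if it generates one (see Definition \ref{def:kummer}).

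Cantat and Dujardin ask for a classification of the pairs with a Zariski dense set of common periodic points, and of the pairs with the same measure of maximal entropy \cite[Question 1.18 and the discussion after it]{CD3}. We show that the two sources above are the only ones. For measures, it suffices that they have a common part.

\begin{thm}\label{thm:measure}
Let $f,g\in\Aut(X)$ be loxodromic. The measures $m_f$ and $m_g$ fail to be mutually singular if and only if $f$ and $g$ share an iterate or both are Kummer examples.
\end{thm}

\begin{thm}\label{thm:periodic}
Let $f,g\in\Aut(X)$ be loxodromic. If $\Per(f)\cap\Per(g)$ is Zariski dense in $X$, then $f$ and $g$ share an iterate or $\langle f,g\rangle$ is a Kummer group.
\end{thm}

A subgroup of $\Aut(X)$ is \emph{non-elementary} if its image in $\mathrm{GL}(H^2(X,\Z))$ contains a non-abelian free group.

\begin{cor}\label{cor:finite}
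Let $\Gamma\subset\Aut(X)$ be non-elementary. If the union of the finite orbits of $\Gamma$ is Zariski dense, then $\Gamma$ is a Kummer group. In particular, if $\Gamma$ is not a Kummer group and preserves no curve, then it has finitely many finite orbits.
\end{cor}

Our last result concerns random dynamics. Let $\mu$ be a Borel probability measure on $\Aut(X)$ such that $\Gamma_\mu\coloneqq\langle\supp\mu\rangle$ is non-elementary and
\begin{equation}\label{eq:moment}
\int\big(\ln\|h\|_{C^1}+\ln\|h^{-1}\|_{C^1}\big)\,d\mu(h)<\infty.
\end{equation}
Consider the invariant measures of the skew product on $(\supp\mu)^\Z\times X$ that project to $\mu^\Z$. Cohen \cite{Co} proved that exactly one of them, denoted $m$, has maximal fiber entropy. That entropy is the Furstenberg exponent $\lambda_\mu$ of the action on cohomology. He asked whether $m$ can arise from a stationary measure outside the Kummer case, both in general and for measures in the Lebesgue class \cite[Appendix D]{Co}. It cannot.

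\begin{thm}\label{thm:random}
For $\mu$ as above, the following are equivalent:
\begin{enumerate}
\item $m$ arises from a $\mu$-stationary measure on $X$;
\item some $\mu$-stationary measure has fiber entropy $\lambda_\mu$;
\item $\Gamma_\mu$ is a Kummer group.
\end{enumerate}
\end{thm}

\subsection{Some remarks}

We recognize Kummer examples through the following theorem. For K3 surfaces, see also \cite{FT}.

\begin{thm}[Cantat--Dupont {\cite[Main Theorem and its first corollary]{CDu}}]\label{thm:CDu}
A loxodromic $f\in\Aut(X)$ is a Kummer example if and only if the Lyapunov exponents of $m_f$ are $\pm\frac12\ln\lambda_f$.
\end{thm}

Cantat and Dujardin proved Corollary \ref{cor:finite} when $\Gamma$ contains a parabolic element and, in addition, either $X$ and $\Gamma$ are defined over a number field or $\Gamma$ preserves no curve \cite{CD2}. They note there that they could not derive rigidity from an equality $m_f=m_g$. Instead they use the classification of measures invariant under groups with parabolic elements. For analogs of Theorem \ref{thm:periodic} on affine surfaces, see \cite{DF,Ab}.

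The closest work to Theorem \ref{thm:measure} is Dujardin's note \cite{Du2} on the equation $m_f=m_g$ for polynomial automorphisms of $\C^2$. It applies the measure rigidity theory of Brown--Rodriguez Hertz \cite{BRH} and Roda \cite{Ro} to a random walk on $\langle f,g\rangle$. One case is left open there, in which the conditional measures are carried by real lines. The same case appears below, and we exclude it on projective surfaces in Section \ref{sec:lines}. We do not use the theorems of \cite{BRH,Ro}. Under the hypothesis of Theorem \ref{thm:measure}, no common invariant measure is given to which they could be applied.

\begin{rmk}
The two Kummer examples in Theorem \ref{thm:measure} need not generate a Kummer group. Let $f$ be a loxodromic Kummer example on a Kummer K3 surface, and let $h$ be an automorphism that does not preserve the union of the sixteen exceptional curves. Then $f$ and $hfh^{-1}$ have different periodic curves, while both have the canonical volume as their measure of maximal entropy.
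\end{rmk}

\begin{rmk}\label{rmk:monomial}
Theorems \ref{thm:measure} and \ref{thm:periodic} fail for birational maps, as the monomial action of $\mathrm{GL}_2(\Z)$ on $(\C^*)^2$ shows.
\end{rmk}

\subsection{Proof outline}

Suppose that $m_f$ and $m_g$ have a common part $\nu\ne0$. We zoom in at a $\nu$-generic point, along scales that are good for all of $f^{\pm1}$ and $g^{\pm1}$. In the limit, each of the four currents $T_f^\pm,T_g^\pm$ becomes the pull-back of one of its own slices by a linear form. The mixed Monge--Amp\`ere inequality shows, after possibly inverting $g$, that $T_g^+\wedge T_f^-$ and $T_f^+\wedge T_g^-$ have the same limit as $m_f$ up to scale. This forces the slices of $T_f^\pm$ to be Lebesgue measures, either on $\C$ or on real lines (Section \ref{sec:slices}).

In the first case Theorem \ref{thm:CDu} applies. In the second, we show that the stable and unstable parametrizations commute, and we assemble them into a rational map $(\C^*)^2\dashrightarrow X$. An iterate of $f$ then behaves like a monomial map near infinity: it brings two points together superexponentially fast. No diffeomorphism of a compact manifold can do this (Section \ref{sec:lines}).

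Theorem \ref{thm:periodic} follows from Theorem \ref{thm:measure}, arithmetic equidistribution and the Manin--Mumford theorem. In Theorem \ref{thm:random}, stationarity says that the fiber measures of $m$ do not depend on the future. The limit classes satisfy many linear relations, since cohomology has finite dimension. Integrating the potentials of these relations by parts, we show that the fiber measures do not depend on the past either. Theorem \ref{thm:measure} then applies.

\section{Preliminaries}

\subsection{Notation and setup}

We refer to \cite{C2} for the following facts. Let $f$ be loxodromic. Then $X$ is rational, or a blow-up of a K3, Enriques or abelian surface. The classes $[T_f^\pm]$ lie in $\NS(X)\otimes\R$ and are nef and isotropic for the intersection form $\langle\cdot,\cdot\rangle$. Each current $T_f^\pm$ has continuous potentials and is the only closed positive current in its class. We normalize so that $m_f=T_f^+\wedge T_f^-$ has mass one. This measure is ergodic, has exponents $\chi^s<0<\chi^u$, and gives no mass to pluripolar sets.

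We call two loxodromic automorphisms $f,g$ \emph{independent} if the four classes $[T_f^\pm]$, $[T_g^\pm]$ are pairwise non-proportional.

\begin{lem}\label{lem:elementary}
Suppose $X$ is not an abelian surface and $f,g\in\Aut(X)$ are loxodromic. Then $\Aut(X)$ is countable and discrete. If $f$ and $g$ are not independent, they share an iterate.
\end{lem}

\begin{proof}
This is well known. The identity component $\Aut(X)^0$ fixes $T_f^\pm$, hence $m_f$. If $X$ is rational, this group is generated by copies of $\C$ and $\C^*$ acting algebraically. By Poincar\'e recurrence they fix $m_f$-almost every point, so they are trivial. In the other cases $X$ has no nonzero holomorphic vector field.

By the theorem of Fujiki and Lieberman, $\Aut(X)$ therefore acts properly discontinuously on the hyperbolic space in $H^{1,1}(X,\R)$. In such a group, two loxodromic elements with a common fixed point at infinity have the same axis, and the stabilizer of that axis is virtually cyclic.
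\end{proof}

\subsection{Kummer groups}\label{sec:kummer}

\begin{defn}\label{def:kummer}
A \emph{Kummer structure} on $X$ is a birational morphism $X\to A/G$, where $A$ is an abelian surface and $G$ is a finite group of automorphisms of $A$ containing no nontrivial translation. Let $p\colon A\dashrightarrow X$ and $\Phi\colon\C^2\dashrightarrow X$ be the induced maps. An automorphism $h$ of $X$ is \emph{affine} for this structure if $h\circ\Phi=\Phi\circ H$ for some affine automorphism $H$ of $\C^2$. A subgroup of $\Aut(X)$ is a \emph{Kummer group} if all its elements are affine for one Kummer structure.
\end{defn}

By analytic continuation, it is enough to check $h\circ\Phi=\Phi\circ H$ on a small open set. The map $H$ normalizes the group of affine maps preserving $\Phi$, so it descends to an automorphism of $A$ normalizing $G$. Thus our definition agrees with those of \cite{CDu,CD2}, and with the simultaneous Kummer examples of \cite{Co}.

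Suppose $f$ is loxodromic and affine. In suitable affine coordinates $(z,w)$, its lift is diagonal with eigenvalues of moduli $\lambda_f^{\pm1/2}$. With this choice of origin, its periodic points in $A$ are the torsion points. The currents $p^*T_f^+$ and $p^*T_f^-$ are multiples of $i\,dz\wedge d\bar z$ and $i\,dw\wedge d\bar w$, so $m_f$ is equivalent to volume. The lines $\{w=\text{const}\}$ are dense in $A$.

\subsection{Potentials and wedges of currents}

We set $dd^c=i\partial\bar\partial$ and take wedges in the sense of Bedford--Taylor. Wedges converge when the local potentials converge uniformly. If $S$ has continuous potentials, then $T\mapsto T\wedge S$ is weakly continuous on closed positive currents.

Let $u,v$ be differences of continuous quasi-plurisubharmonic functions on $X$, and let $T$ be a closed positive $(1,1)$-current. Then
\begin{equation}\label{eq:ibp}
\int u\,dd^cv\wedge T=\int v\,dd^cu\wedge T,\qquad -\int u\,dd^cu\wedge T\geq0.
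\end{equation}

\begin{thm}[Dinew {\cite[Theorem 1.3]{Di}}]\label{thm:dinew}
Let $P,Q$ be closed positive $(1,1)$-currents on $X$ with continuous potentials, and let $\nu$ be a positive measure vanishing on pluripolar sets. If $P\wedge P\geq\nu$ and $Q\wedge Q\geq\nu$, then $P\wedge Q\geq\nu$.
\end{thm}

The last assertion of the next lemma is a version of a result of Dinh and Sibony \cite{DS}; see also \cite{CDu}.

\begin{lem}\label{lem:psi}
Let $S$ be a closed positive $(1,1)$-current with continuous potentials, such that $[S]\in\NS(X)\otimes\R$ is nef and $\int S\wedge S>0$. There exist a K\"ahler form $\kappa$, a proper algebraic subset $Z$, and a continuous function $\psi\colon X\to[-\infty,0]$, finite off $Z$, such that
\begin{equation}\label{eq:psi}
\zeta^*S+dd^c(\psi\circ\zeta)\geq\zeta^*\kappa
\end{equation}
for every holomorphic map $\zeta$ from a connected Riemann surface whose image is not contained in $Z$. In particular, a nonconstant entire curve $\zeta$ with $\zeta^*S=0$ lies in $Z$.
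\end{lem}

\begin{proof}
The class $[S]$ is big, so it is the sum of a K\"ahler class $[\kappa]$ and the class of an effective $\R$-divisor $E$. Take $Z=\supp E$ and $\psi\leq0$ with $S+dd^c\psi=\kappa+[E]$. This gives \eqref{eq:psi}. If $\zeta$ is entire, does not lie in $Z$, and satisfies $\zeta^*S=0$, then $\psi\circ\zeta$ is subharmonic and bounded above. It is therefore constant, and $\zeta^*\kappa=0$.
\end{proof}

\subsection{Recollections from Pesin theory}\label{sec:pesin}

Let $f$ be loxodromic and fix a small $\epsilon$ with $0<\epsilon<\frac13\min(\chi^u,|\chi^s|)$. The following holds on an invariant set of full $m_f$-measure; see \cite{LY} and \cite[Section 3]{CDu}. We use the maximum norm on $\C^2$.

There is a measurable function $L\geq1$ with $L(f^{\pm1}x)\leq e^\epsilon L(x)$, and there are holomorphic charts $\phi_x$ centered at $x$ that send the coordinate directions to $E^u(x)$ and $E^s(x)$. The map $\phi_x$ is $1$-Lipschitz and its inverse is $L(x)$-Lipschitz. The map $f_x=\phi_{fx}^{-1}\circ f\circ\phi_x$ is defined for $\|z\|<1/L(x)$, and there
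\begin{equation}\label{eq:charts}
Df_x(0)=\operatorname{diag}(a(x),b(x)),\qquad\|Df_x(z)-Df_x(0)\|\leq L(x)\|z\|,
\end{equation}
with $\big|\ln|a(x)|-\chi^u\big|\leq\epsilon$ and $|b(x)|<1$.

The unstable manifold $W^u(x)$ is the image of an injective holomorphic immersion $\zeta_x^u\colon\C\to X$. We choose it measurably in $x$, with $\zeta^u_x(0)=x$ and $\|(\zeta_x^u)'(0)\|=1$. Then
\[
f\circ\zeta_x^u(z)=\zeta^u_{fx}(c(x)z),\qquad |c(x)|=\|Df|_{E^u(x)}\|.
\]
Two such parametrizations have disjoint images or differ by an affine map of $\C$. Stable manifolds have parametrizations $\zeta_x^s$ with the same properties.

\begin{defn}
The \emph{unstable} and \emph{stable slices} at $x$ are the measures on $\C$ given by
\[
\alpha_x\coloneqq(\zeta_x^u)^*T_f^+,\qquad\beta_x\coloneqq(\zeta_x^s)^*T_f^-.
\]
\end{defn}

The slices have no atoms, since the potentials are continuous. The pull-back of $\alpha_{fx}$ by $z\mapsto c(x)z$ is $\lambda_f\alpha_x$. The conditional measures of $m_f$ along unstable and stable manifolds are proportional to the slices, and
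\[
(\zeta_x^u)^*T_f^-=0,\qquad(\zeta_x^s)^*T_f^+=0;
\]
see \cite{BLS,C1,Du1,CDu}. In particular, $0$ belongs to $\supp\alpha_x$ and $\supp\beta_x$ almost surely.

\section{Translation invariance of slices}\label{sec:slices}

A \emph{Haar measure of dimension $d$} on $\C$ will mean a positive multiple of Lebesgue measure on a real vector subspace of dimension $d$. The main result of this section is the following.

\begin{prop}\label{prop:haar}
Let $f,g$ be independent, and suppose $\nu\coloneqq\min(m_f,m_g)$ is nonzero. There is $d\in\{1,2\}$ such that, for $m_f$-almost every $x$, the slices $\alpha_x$ and $\beta_x$ of $f$ are both Haar measures of dimension $d$.
\end{prop}

\subsection{Supporting results}

For a Radon measure $\alpha$ on $\C$, let $G(\alpha)$ be the closed group of translations preserving $\alpha$.

\begin{lem}\label{lem:connected}
For $m_f$-almost every $x$, the groups $G(\alpha_x)$ and $G(\beta_x)$ are real vector subspaces of $\C$.
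\end{lem}

\begin{proof}
Let $\rho(x)\in(0,\infty]$ be the distance from $0$ to the non-identity components of $G(\alpha_x)$. Since $G(\alpha_{fx})=c(x)G(\alpha_x)$, we have $\rho(f^{-n}x)\to0$ almost everywhere on $\{\rho<\infty\}$. By Poincar\'e recurrence this set is null. The stable case is the same.
\end{proof}

The next lemma is a renormalization in the spirit of \cite{CDu}, carried out on a full neighborhood of the point. We fix a finite holomorphic atlas and write $x+v$ for translation in a chart containing $x$.

\begin{lem}\label{lem:zoom}
Let $K$ be a compact set with $m_f(K)>9/10$, on which $L$ is bounded and $y\mapsto\zeta_y^u$ is continuous. For $m_f$-almost every $x$ there is a set $\mathcal T\subset\R_{>0}$ of lower density at least $4/5$ with the following property. Every sequence $t_j\to\infty$ in $\mathcal T$ has a subsequence along which, for suitable integers $n_j$,
\[
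f^{n_j}(x+e^{-t_j}v)\to\zeta_y^u(\pi(v))
\]
locally uniformly in $v\in\C^2$. Here $y\in K$, and $\pi$ is a linear form with kernel $E^s(x)$.
\end{lem}

\begin{proof}
Write $a_k=a(f^kx)$, $b_k=b(f^kx)$ and $A_k=|a_0\cdots a_{k-1}|$. Let $\mathcal T$ be the union of the intervals $[\ln A_n,\ln A_{n+1})$ over those $n\geq1$ with $f^nx\in K$. By the ergodic theorem, its complement has upper density at most $\frac{\chi^u+\epsilon}{\chi^u-\epsilon}\cdot\frac1{10}\leq\frac15$.

Let $t\in\mathcal T$ be large, let $n$ be the corresponding integer, and set $r=e^{-t}$. Let $\pi_0$ be the linear form with kernel $E^s(x)$ that equals $1$ on $(\zeta_x^u)'(0)$. Then
\[
f^n\big(\zeta_x^u(r\pi_0v)\big)=\zeta^u_{f^nx}(c_nr\pi_0v),\qquad|c_n|=\|Df^n|_{E^u(x)}\|.
\]
Since $f^nx\in K$, the ratio $|c_n|/A_n$ is bounded above and below, and so is $|c_n|r$. The right side therefore has a subsequential limit of the required form. It remains to prove that
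\begin{equation}\label{eq:shadow}
d\big(f^n(x+rv),\,f^n(\zeta_x^u(r\pi_0v))\big)\to0
\end{equation}
uniformly for bounded $v$.

Let $z_0,z_0'$ be the coordinates of $x+rv$ and $\zeta_x^u(r\pi_0v)$ in the chart $\phi_x$. Their norms are at most $\rho=Cr$, and their first coordinates differ by $O(\rho^2)$. For $k\leq n$ put
\[
\tau_k\coloneqq L(f^kx)\rho A_k\leq C'e^{-(\chi^u-2\epsilon)(n-k)}.
\]
Fix $q$, independent of $n$, with $\sum_{k\leq n-q}\tau_k\leq1/4$. Let $z_k,z_k'$ be the orbits of $z_0,z_0'$ in the charts. As long as $\|z_k\|\leq2\rho A_k$, the point $z_k$ lies in the domain of \eqref{eq:charts}, and $\|z_{k+1}\|\leq|a_k|(1+2\tau_k)\|z_k\|$. By induction, $\|z_k\|,\|z_k'\|\leq2\rho A_k$ for all $k\leq n-q$.

The differences $\Delta_k=z_k-z_k'$ thus satisfy
\[
\|\Delta_{k+1}-\operatorname{diag}(a_k,b_k)\Delta_k\|\leq2\tau_k\|\Delta_k\|\leq8\tau_k\rho A_k.
\]
The second bound gives
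\[
\frac{\|\Delta_k\|}{\rho A_k}\leq O(\rho)+\frac2{A_k}+8\sum_{i<k}\tau_i,
\]
which tends to $0$ for $k=\lfloor n/2\rfloor$. By the first bound, this ratio at most doubles between times $\lfloor n/2\rfloor$ and $n-q$. Since $\rho A_{n-q}$ is bounded, $\Delta_{n-q}\to0$. Applying $f^q$ proves \eqref{eq:shadow}.
\end{proof}

The tangency argument in the next proof is that of \cite[Lemma 6.4]{BLS} and \cite[Lemma 11.3]{CD1}.

\begin{lem}\label{lem:transverse}
In the setting of Proposition \ref{prop:haar}, the four lines $E^{s}_f(x)$, $E^u_f(x)$, $E_g^{s}(x)$, $E_g^u(x)$ are distinct for $\nu$-almost every $x$.
\end{lem}

\begin{proof}
Suppose not. After inverting $f$ or $g$, we have $E_f^s=E_g^s$ on a compact set $A$ of generic points with $\nu(A)>0$. We may assume that the stable parametrizations of $g$ vary continuously on $A$. We may also assume that $A$ avoids the set $Z$ given by Lemma \ref{lem:psi} for $S=T_f^++T_g^+$. The stable conditionals of $m_f$ have no atoms, so there exist $x\in A$ and points $x_k\in A\cap W_f^s(x)$, different from $x$, that converge to $x$ within the leaf.

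We first show that $W_f^s(x)$ and $W_g^s(x)$ have the same germ at $x$. In local coordinates centered at $x$, these germs are $\{w=h(z)\}$ and $\{w=0\}$ respectively. Suppose $h\not\equiv0$, and write $x_k=(z_k,h(z_k))$. For large $k$, the leaf $W_g^s(x_k)$ contains a graph $\{w=h_k(z)\}$ through $x_k$ over a fixed disk, with $|h_k|<1$. Since $h_k(z_k)\neq0$ and stable manifolds of $g$ do not cross, $h_k$ has no zeros. Harnack's inequality for the positive harmonic function $-\ln|h_k|$ gives $|h_k'/h_k|\leq-C\ln|h_k|$ near $0$. The graphs of $h$ and $h_k$ are tangent at $x_k$, so
\[
|h'(z_k)/h(z_k)|\leq-C\ln|h(z_k)|.
\]
The left side has order $1/|z_k|$ and the right side has order $\ln(1/|z_k|)$. This is a contradiction, so the germs agree.

Now let $\zeta,\xi\colon\C\to X$ parametrize $W^s_f(x)$ and $W_g^s(x)$. Glue two copies of $\C$ by identifying the parameters at which $\zeta$ and $\xi$ define the same germ of curve. By the identity theorem the result is Hausdorff, so it is a connected Riemann surface containing $\C$ as an open subset. By uniformization, each copy of $\C$ omits at most one point of it. Since $\xi^*T_g^+=0$, the measure $\zeta^*T_g^+$ vanishes off at most one point, hence everywhere. Thus $\zeta^*S=0$ and $\zeta(0)\notin Z$, contradicting Lemma \ref{lem:psi}.
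\end{proof}

\subsection{Proof of Proposition \ref{prop:haar}}

Say that a measure on $\C$ has \emph{type} $d\in\{1,2\}$ if it is a Haar measure of dimension $d$, and type $0$ otherwise. By ergodicity, the types of $\alpha_x$ and $\beta_x$ are almost surely constant. For each of $f^{\pm1},g^{\pm1}$, choose a compact set as in Lemma \ref{lem:zoom}. We take it to consist of points where the slices have their almost sure type, contain $0$ in their support, and satisfy Lemma \ref{lem:connected}.

\medskip\noindent\textbf{Step 1. The mixed wedges.}
For $s,t>0$, the currents $sT_f^++s^{-1}T_f^-$ and $tT_g^++t^{-1}T_g^-$ have squares $2m_f$ and $2m_g$. By Theorem \ref{thm:dinew}, their wedge is at least $2\nu$. Let $h_{\pm\pm}$ be the densities, with respect to $\nu$, of the absolutely continuous parts of the four measures $T_f^\pm\wedge T_g^\pm$. Then $\nu$-almost everywhere
\[
st\,h_{++}+\frac1{st}h_{--}+\frac st\,h_{+-}+\frac ts\,h_{-+}\geq2
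\]
for all rational $s,t>0$. Taking the infimum gives $\sqrt{h_{++}h_{--}}+\sqrt{h_{+-}h_{-+}}\geq1$. After replacing $g$ by $g^{-1}$ if necessary, $h_{+-}h_{-+}>0$ on a set of positive $\nu$-measure.

Fix a generic point $x$ of this set. By the Lebesgue--Besicovitch differentiation theorem, for each of the two measures $\sigma=T_g^+\wedge T_f^-$ and $\sigma=T_f^+\wedge T_g^-$ there is $c_\sigma\in(0,\infty)$ such that
\begin{equation}\label{eq:density}
|\sigma-c_\sigma m_f|(B(x,r))=o\big(m_f(B(x,r))\big)\qquad(r\to0).
\end{equation}

\medskip\noindent\textbf{Step 2. Passing to the limit.}
The four sets $\mathcal T$ given by Lemma \ref{lem:zoom} for $f^{\pm1},g^{\pm1}$ have unbounded intersection. Choose $t_j\to\infty$ along which all four limits exist, and set $\iota_j(v)=x+e^{-t_j}v$. Then
\[
\lambda_f^{n_j}\iota_j^*T_f^+=(f^{n_j}\circ\iota_j)^*T_f^+\to\pi^*\alpha_y,
\]
with uniform convergence of local potentials. The same holds for the other three currents.

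Take the linear forms associated to $f$ and $f^{-1}$ as coordinates $(z,w)$. Suitable positive multiples of $\iota_j^*T_f^+$, $\iota_j^*T_f^-$ and $\iota_j^*T_g^+$ then converge to
\[
z^*\alpha,\qquad w^*\beta,\qquad(z+aw)^*\gamma.
\]
Here $\alpha$ is an unstable slice of $f$ and $\beta$ is a stable slice of $f$, taken at points of our compact sets. The measure $\gamma$ is nonzero, and $a\neq0$ by Lemma \ref{lem:transverse}.

Multiples of $\iota_j^*m_f$ therefore converge to $\alpha\otimes\beta$, and multiples of $\iota_j^*(T_g^+\wedge T_f^-)$ converge to $(z+aw)^*\gamma\wedge w^*\beta$. Both limits are nonzero. By \eqref{eq:density} they are proportional:
\[
(z+aw)^*\gamma\wedge w^*\beta=c\,\alpha\otimes\beta,\qquad c>0.
\]
Disintegrate over $w$. For $\beta$-almost every $w$, the translate of $\gamma$ by $-aw$ equals $c\alpha$. By continuity this holds for every $w\in\supp\beta$, including $w=0$. Hence $a\cdot\supp\beta\subset G(\alpha)$. The same argument with $T_f^+\wedge T_g^-$ gives $a'\cdot\supp\alpha\subset G(\beta)$ for some $a'\neq0$.

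Since both supports contain $0$, we also have $G(\alpha)\subset\supp\alpha$ and $G(\beta)\subset\supp\beta$. Therefore
\[
\dim G(\alpha)\leq\dim\Span_\R(\supp\alpha)\leq\dim G(\beta)\leq\dim\Span_\R(\supp\beta)\leq\dim G(\alpha).
\]
So $\alpha$ and $\beta$ are Haar measures on the subspaces $G(\alpha)$ and $G(\beta)$, which have the same dimension $d$. There are no atoms, so $d\geq1$. Since $\alpha$ and $\beta$ have the almost sure types, the proposition follows.\qed

\section{Slices are not Lebesgue measures on lines}\label{sec:lines}

This section concerns a single automorphism. Its main result is the following.

\begin{prop}\label{prop:lines}
There is no loxodromic $f\in\Aut(X)$ for which $\alpha_x$ and $\beta_x$ are both Haar measures of dimension $1$ for $m_f$-almost every $x$.
\end{prop}

Suppose that such an $f$ exists. Write $\lambda=\lambda_f$, $T^\pm=T_f^\pm$ and $S=T^++T^-$, and take $\psi,\kappa,Z$ from Lemma \ref{lem:psi}. Let
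\[
\ell\coloneqq dd^c|\im z|,
\]
which is Lebesgue measure on $\R\subset\C$.

\begin{rmk}\label{rmk:ell}
Let $h$ be a holomorphic germ at a real point, with $h^*\ell=c\ell$ for some $c>0$. Comparing supports and densities, $h$ is real and $|h'|=c$ on $\R$. Hence $h(z)=\pm cz+a$ with $a\in\R$.
\end{rmk}

Fix an invariant set $\Lambda\subset X\setminus Z$ of full measure, consisting of recurrent points at which Section \ref{sec:pesin} applies and both slices are Haar of dimension $1$. The slices give the conditional measures. So, after removing countably many null sets, we may assume that $\zeta_x^u(z)\in\Lambda$ for $\alpha_x$-almost every $z$ and $\zeta_x^s(z)\in\Lambda$ for $\beta_x$-almost every $z$, whenever $x\in\Lambda$.

Let $\cU$ be the set of affine reparametrizations $\zeta$ of the maps $\zeta_x^u$, $x\in\Lambda$, that satisfy $\zeta^*T^+=\ell$. Define $\cS$ in the same way from $\zeta_x^s$ and $T^-$. Every $x\in\Lambda$ is the value at $0$ of an element of each family. Every element of either family sends almost every real number into $\Lambda$. Both families are stable under precomposition with $z\mapsto\pm z+t$ for $t\in\R$. Moreover,
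\[
f^n\zeta(\lambda^{-n}\,\cdot)\in\cU\quad\text{for }\zeta\in\cU,\qquad f^n\xi(\lambda^n\,\cdot)\in\cS\quad\text{for }\xi\in\cS.
\]

\subsection{Supporting results}

We first establish compactness of the normalized parametrizations. Cantat and Dupont \cite{CDu} take the corresponding step for Haar measures of dimension $2$. Write $\D_r$ for the disk of radius $r$ about $0$.

\begin{lem}\label{lem:equi}
For every compact $Q\subset X\setminus Z$ there exist $\delta,C>0$ with the following property. Let $\zeta\colon\D_1\to X$ be holomorphic, with $\zeta(0)\in Q$ and $\zeta^*S=dd^cv$ for some $1$-Lipschitz function $v$. Then $\|\zeta'\|\leq C$ on $\D_\delta$.
\end{lem}

\begin{proof}
The function $u=\psi\circ\zeta+v-v(0)$ satisfies $u\leq1$, $u(0)\geq\min_Q\psi$ and $dd^cu\geq\zeta^*\kappa$. By Jensen's formula,
\[
\int_{\D_r}\zeta^*\kappa\leq\frac{\pi(1-\min_Q\psi)}{\ln(1/r)}.
\]
There are constants $\epsilon_0,C_0>0$ such that every holomorphic map $\D_\delta\to X$ of area less than $\epsilon_0$ has derivative at most $C_0/\delta$ at the center \cite[Lemma 4.3.1]{MS}. Choose $\delta$ so that the bound above is less than $\epsilon_0$ for $r=2\delta$, and apply this to disks of radius $\delta$ centered in $\D_\delta$.
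\end{proof}

The lemma applies to all complex translates of elements of $\cU\cup\cS$.

\begin{lem}\label{lem:cont}
Let $\zeta_k,\zeta\in\cU$ with $\zeta_k(0)\to\zeta(0)\notin Z$. For suitable signs, $\zeta_k(\pm z)\to\zeta(z)$ uniformly on a disk about $0$ that depends only on $\zeta$. The same holds for $\cS$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:equi}, the sequence is normal on such a disk. Let $\zeta_\infty$ be a limit; then $\zeta_\infty^*T^+=\ell$. Choose coordinates near $\zeta(0)$ in which a small disk of $\zeta$ is $\{w=0\}$. Unstable manifolds do not cross, so on a fixed small disk each $w\circ\zeta_k$ vanishes either identically or nowhere. Since $w\circ\zeta_\infty(0)=0$, Hurwitz's theorem gives $w\circ\zeta_\infty\equiv0$. Thus $\zeta_\infty=\zeta\circ h$ near $0$, where $h(0)=0$ and $h^*\ell=\ell$. By Remark \ref{rmk:ell}, $\zeta_\infty(z)=\zeta(\pm z)$.
\end{proof}

The next lemma says that stable holonomies are isometries.

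\begin{lem}\label{lem:holonomy}
Let $\zeta_1,\zeta_2\in\cU$, let $J\subset\R$ be an open interval, and let $h\colon J\to\C$ be continuous and injective. Suppose that for each $t$ in a dense subset of $J$ there is $\xi\in\cS$ such that $\zeta_1(t)$ and $\zeta_2(h(t))$ lie in $\xi(\D_1)$. Then $h(t)=\pm t+a$ for some $a\in\R$.
\end{lem}

\begin{proof}
Let $Q\subset X\setminus Z$ be compact. For $t$ in the dense subset, the images of the two points under $f^n$ lie on $f^n\xi(\lambda^n\,\cdot)\in\cS$, at parameters at most $2\lambda^{-n}$ apart. By Lemma \ref{lem:equi}, for all large $n$,
\begin{equation}\label{eq:contract}
d\big(f^n\zeta_1(t),f^n\zeta_2(h(t))\big)\leq2C\lambda^{-n}\quad\text{whenever }f^n\zeta_1(t)\in\operatorname{int}Q.
\end{equation}
By continuity this holds for all $t\in J$.

For almost every $t\in J$, the point $y=\zeta_1(t)$ lies in $\Lambda$. Fix such a $t$, and let $n\to\infty$ along a sequence with $f^ny\to y$. By Lemma \ref{lem:cont}, along a subsequence $f^n\zeta_1(t+\lambda^{-n}z)\to\zeta_1(t+\epsilon_1z)$ near $z=0$, where $\epsilon_1=\pm1$. By \eqref{eq:contract},
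\begin{equation}\label{eq:limit}
f^n\zeta_2\big(h(t+\lambda^{-n}\tau)\big)\to\zeta_1(t+\epsilon_1\tau)\quad\text{for all small }\tau\in\R.
\end{equation}

Suppose $h(t)\notin\R$. Then $(f^n\zeta_2)^*S=0$ on a fixed disk about $h(t)$, and $f^n\zeta_2(h(t))\to y$. By Lemma \ref{lem:equi}, the maps $f^n\zeta_2$ are equicontinuous at $h(t)$. The limit in \eqref{eq:limit} would then be independent of $\tau$, which is false. Hence $h$ is real almost everywhere. It is therefore real everywhere, and strictly monotone.

Now assume also that $h$ is differentiable at $t$. The maps $z\mapsto f^n\zeta_2(h(t)+\lambda^{-n}z)$ belong to $\cU$. Along a further subsequence, they converge to $\zeta_1(t+\epsilon_2z)$ near $0$, where $\epsilon_2=\pm1$. Comparing with \eqref{eq:limit} gives $\epsilon_2h'(t)=\epsilon_1$. So $|h'|=1$ almost everywhere, and by monotonicity $|h(t)-h(t')|\geq|t-t'|$. The hypothesis also holds for $(\zeta_2,\zeta_1,h^{-1})$, which gives the reverse inequality.
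\end{proof}

We will need the following case of the cross theorem for meromorphic functions.

\begin{thm}[{\cite[Theorems 1.1 and 4.1, and Section 6]{JP}}]\label{thm:cross}
Let $I_1,I_2$ be subsets of full measure in an open interval of $\R$, both containing $0$. Let $F$ be a $\PP^1$-valued function on $(I_1\times\C)\cup(\C\times I_2)$ that is bounded near $(0,0)$. Suppose $F(u,\cdot)$ and $F(\cdot,s)$ are meromorphic on $\C$ for all $u\in I_1$ and $s\in I_2$. Then there is a meromorphic function on $\C^2$ that is holomorphic near $(0,0)$ and agrees there with $F$.
\end{thm}

Indeed, the holomorphic cross theorem extends $F$ to a small bidisk $D\times D$. Rothstein's theorem extends it meromorphically to a neighborhood of the cross over $I_1\cap D$ and $I_2\cap D$. The envelope of meromorphy of such a neighborhood is $\C^2$.

\subsection{Proof of Proposition \ref{prop:lines}}\ 

\medskip\noindent\textbf{Step 1. The parametrizations commute.}
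Fix $x\in\Lambda$, and take $\zeta_0\in\cU$ and $\xi_0\in\cS$ with $\zeta_0(0)=\xi_0(0)=x$. Let
\[
I_1=\{u\in(-\epsilon,\epsilon):\zeta_0(u)\in\Lambda\},\qquad I_2=\{s\in(-\epsilon,\epsilon):\xi_0(s)\in\Lambda\},
\]
where $\epsilon>0$ will be reduced finitely many times. For $u\in I_1$ and $s\in I_2$, choose $\xi_u\in\cS$ and $\zeta_s\in\cU$ with $\xi_u(0)=\zeta_0(u)$ and $\zeta_s(0)=\xi_0(s)$. By Lemma \ref{lem:cont}, we can choose the signs so that $\xi_u\to\xi_0$ and $\zeta_s\to\zeta_0$ uniformly on a fixed disk $\D_\delta\subset\D_1$ as $u,s\to0$.

Take a small coordinate bidisk whose horizontal and vertical axes are parametrized by $\zeta_0$ and $\xi_0$. Then $\xi_u(\D_\delta)$ contains a vertical graph $V_u$ through $(u,0)$, and $\zeta_s(\D_\delta)$ contains a horizontal graph $H_s$ through $(0,s)$. These graphs are close to the axes. The $V_u$ are pairwise disjoint, so by Hurwitz's theorem any two limits of them are disjoint or equal. Hence they extend to a continuous family of disjoint graphs indexed by all $u\in(-\epsilon,\epsilon)$.

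For $s\in I_2$, the intersection $V_u\cap H_s$ is a single point $\zeta_s(h_s(u))$. The map $h_s$ is continuous and injective, and $h_s(0)=0$. By Lemma \ref{lem:holonomy}, $h_s(u)=\pm u$. Since $h_s(u)\to u$ as $s\to0$, the sign is $+$ for small $s$. The same argument for $f^{-1}$ shows that the intersection point is $\xi_u(s)$ for small $u\in I_1$. After reducing $\epsilon$,
\[
\zeta_s(u)=\xi_u(s)\qquad\text{for all }(u,s)\in I_1\times I_2.
\]

Embed $X$ in $\PP^N$ and apply Theorem \ref{thm:cross} to affine coordinates at $x$. We obtain a meromorphic map $\Psi\colon\C^2\dashrightarrow X$ such that
\begin{equation}\label{eq:Psi}
\Psi(\cdot,s)=\zeta_s,\qquad\Psi(u,\cdot)=\xi_u
\end{equation}
for all small $s\in I_2$ and $u\in I_1$. The map $\Psi$ is holomorphic off a discrete set, and it is a local biholomorphism at the origin.

\medskip\noindent\textbf{Step 2. The pull-backs of the currents.}
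We claim that, in the complex coordinates $(u,s)$,
\begin{equation}\label{eq:pullback}
\Psi^*T^+=dd^c|\im u|,\qquad\Psi^*T^-=dd^c|\im s|.
\end{equation}
The current $\Psi^*T^+$ extends across the indeterminacy points, so it equals $dd^cV$ for a plurisubharmonic function $V$ on $\C^2$. By \eqref{eq:Psi}, $V(u,\cdot)$ is harmonic for almost every small real $u$. These $u$ form a non-polar set.

Let $M(u,s)$ be the average of $V(u,e^{i\theta}s)$ over $\theta$; it is plurisubharmonic. Fix $R>0$ and $b>\sup_{\D_R}V(\cdot,0)$. The set $\{M<b\}\subset\D_R\times\C$ is a pseudoconvex Hartogs domain $\{|s|<\rho(u)\}$. So $-\ln\rho$ is subharmonic or identically $-\infty$. It equals $-\infty$ on a non-polar set, hence $\rho\equiv\infty$. Thus every $M(u,\cdot)$ is bounded above, and therefore constant.

It follows that $\partial_s\bar\partial_sV=0$. By positivity, the mixed coefficients of $dd^cV$ also vanish. Since $dd^cV$ is closed, it is the pull-back of a measure on the $u$-plane, and this measure is $\ell$ by \eqref{eq:Psi}. The argument for $T^-$ is symmetric. In particular, $\Psi^*m_f$ is Lebesgue measure on $\R^2$.

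\medskip\noindent\textbf{Step 3. Periodicity.}
Let $O\subset\R^2$ be the open set of full measure on which $\Psi$ is a local biholomorphism. Suppose that $f^n\Psi(y)=\Psi(y')$ for some $y,y'\in O$ and $n\geq0$. Then $f^n\Psi=\Psi\tau$ for a biholomorphic germ $\tau=(\tau_1,\tau_2)$ sending $y$ to $y'$.

By \eqref{eq:pullback}, $\tau_1$ is real on $\{\im u=0\}$. It is therefore constant on each complex line $\{u=t\}$ with $t$ real, and so depends only on $u$. Likewise $\tau_2$ depends only on $s$. By Remark \ref{rmk:ell},
\begin{equation}\label{eq:tau}
\tau(u,s)=(\pm\lambda^nu+a,\ \pm\lambda^{-n}s+b),\qquad a,b\in\R,
\end{equation}
and $f^n\Psi=\Psi\tau$ on all of $\C^2$.

Let $\Pi\subset\R^2$ be the group of real translations preserving $\Psi$. It is discrete, because $\Psi$ is injective near $0$. The case $n=0$ of \eqref{eq:tau} shows that $\Psi$ is at most four-to-one on $O/\Pi$. Locally it sends Lebesgue measure to $m_f$, so $\R^2/\Pi$ has area at most $4$. Hence $\Pi$ is a lattice in $\R^2$, and $\Psi$ descends to $\C^2/\Pi\cong(\C^*)^2$. The coordinates $z_1,z_2$ on this quotient are characters of the form $e^{i(k_1u+k_2s)}$, with $k_1,k_2\in\R$.

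\medskip\noindent\textbf{Step 4. Rationality.}
Choose a small bidisk about $(1,1)\in(\C^*)^2$ that $\Psi$ maps holomorphically into an affine chart of $\PP^N$ and away from $Z$. Let $\zeta\colon\C^*\to X$ be the restriction of $\Psi$ to a coordinate line meeting this bidisk. By \eqref{eq:psi} and \eqref{eq:pullback}, the function
\[
W=\psi\circ\zeta+|\im u|+|\im s|
\]
on this line satisfies $dd^cW\geq\zeta^*\kappa$ and $W(z)\leq C\big(1+\big|\ln|z|\big|\big)$. A subharmonic function on $\C^*$ with this growth has finite Riesz mass. So $\zeta$ has finite area and extends to $\PP^1$.

The coordinates of $\Psi$ are thus holomorphic on the bidisk and rational in each variable separately. By the Hurwitz--Weierstrass theorem \cite[Chapter IX]{BM}, they are rational in $(z_1,z_2)$.

\medskip\noindent\textbf{Step 5. The contradiction.}
In homogeneous coordinates, $\Psi$ is now a finite sum
\[
\Psi(u,s)=\Big[\sum_kv_k\,e^{i(k_1u+k_2s)}\Big],\qquad v_k\in\C^{N+1}\setminus\{0\},
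\]
over characters $k=(k_1,k_2)$ of $\R^2/\Pi$. Since $\zeta_0$ is injective, $\Pi\cap(\R\times\{0\})=\{0\}$. So the $u$-axis is dense in $\R^2/\Pi$, and distinct characters have distinct $k_1$. One term of the sum therefore dominates as $\im u\to+\infty$, and one as $\im u\to-\infty$. Hence there exist $x_\pm\in X$ and $c,C>0$ such that
\begin{equation}\label{eq:decay}
d(\Psi(u,s),x_\pm)\leq Ce^{-c|\im u|}\qquad\text{for }s\in\R\text{ and }\pm\im u\geq C.
\end{equation}

The set $\Psi(O)$ has positive $m_f$-measure. By Poincar\'e recurrence, \eqref{eq:tau} occurs for some $n\geq1$. Iterating,
\[
f^{nj}\zeta_0(u)=\Psi(\pm\lambda^{nj}u+a_j,\,b_j),\qquad a_j,b_j\in\R.
\]
By \eqref{eq:decay}, the images of the distinct points $\zeta_0(i)$ and $\zeta_0(2i)$ under $f^{nj}$ are at distance at most $2C\exp(-c\lambda^{nj})$ for large $j$. But $f^{-1}$ is Lipschitz on $X$, so this distance decreases at most exponentially in $j$. This contradiction proves the proposition.\qed

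\section{Proof of Theorem \ref{thm:measure}}

If $f$ and $g$ share an iterate, then $m_f=m_g$. If both are Kummer examples, then both measures are equivalent to volume.

Conversely, suppose $m_f$ and $m_g$ are not mutually singular. If $X$ is abelian, there is nothing to prove. Otherwise, by Lemma \ref{lem:elementary}, we may assume that $f$ and $g$ are independent. By Propositions \ref{prop:haar} and \ref{prop:lines}, the slices of $f$ are almost surely Haar measures of dimension $2$. Let $\rho(x)$ be the density of $\alpha_x$. Equivariance gives
\[
\rho(fx)\,|c(x)|^2=\lambda_f\,\rho(x).
\]
Iterating along the returns to a set where $\ln\rho$ is bounded yields $\chi^u=\frac12\ln\lambda_f$. Likewise $\chi^s=-\frac12\ln\lambda_f$. By Theorem \ref{thm:CDu}, $f$ is a Kummer example. By symmetry, so is $g$.\qed

\section{Proofs of Theorem \ref{thm:periodic} and Corollary \ref{cor:finite}}

The following proposition is proved in Appendix \ref{app:arith} by arithmetic equidistribution.

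\begin{prop}\label{prop:arith}
Suppose $H^1(X,\mathcal O_X)=0$. Let $f,g$ be loxodromic, with $\Per(f)\cap\Per(g)$ Zariski dense. After conjugating $(X,f,g)$ by a suitable field automorphism of $\C$, we have $m_f=m_g$.
\end{prop}

We also need to compare two Kummer structures.

\begin{lem}\label{lem:raynaud}
Let $f,g$ be loxodromic Kummer examples with $\Per(f)\cap\Per(g)$ Zariski dense. If $f$ is affine for a Kummer structure, then $g$ is affine for the same structure.
\end{lem}

\begin{proof}
Let $(A,p,\Phi)$ be the given structure, and let $(A',p',\Phi')$ be one for which $g$ is affine. Choose origins as in Section \ref{sec:kummer}. Let $X^0\subset X$ be a Zariski open set over which $p$ and $p'$ are finite \'etale covers. Let $W\subset A\times A'$ be the closure of a component of their fiber product over $X^0$.

A point of this fiber product above a common periodic point is periodic in both coordinates, hence torsion. So torsion points are Zariski dense in $W$. By Raynaud's theorem \cite{Ra}, an irreducible subvariety with this property is a translate of an abelian subvariety. Both projections from $W$ are dominant and generically finite, so $W$ lifts to the graph of an affine automorphism $H$ of $\C^2$. Then $\Phi=\Phi'\circ H$, and $g$ is affine for $\Phi$.
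\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:periodic}]
If $X$ is a blow-up of an abelian surface, then every automorphism descends to that surface, and $\Aut(X)$ is a Kummer group. Otherwise $H^1(X,\mathcal O_X)=0$. The hypotheses and the conclusion are invariant under field automorphisms of $\C$; note that $\lambda_f$ is the spectral radius of $f^*$ on $\NS(X)$. By Proposition \ref{prop:arith} we may therefore assume $m_f=m_g$. Now apply Theorem \ref{thm:measure} and Lemma \ref{lem:raynaud}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
Any two elements of $\Gamma$ have a Zariski dense set of common periodic points. Every loxodromic element of $\Gamma$ is independent of some other one, so it is a Kummer example by Theorem \ref{thm:periodic}. By Lemma \ref{lem:raynaud}, all loxodromic elements are affine for one Kummer structure.

These elements generate $\Gamma$. Indeed, let $h\in\Gamma$ and let $g\in\Gamma$ be loxodromic. Then $hg^n$ is loxodromic for large $n$, unless $h$ sends the attracting fixed point of $g$ at infinity to the repelling one. This exception cannot occur for every $g$, because the pairs of fixed points are dense in the square of the limit set.

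For the last assertion, the Zariski closure of the union of the finite orbits is a proper invariant subset. It contains no curve, so it is finite.
\end{proof}

\section{Proof of Theorem \ref{thm:random}}

The equivalence of (1) and (2) follows from \cite[Theorem 1.1]{Co}, and (3) implies (1) by \cite[Appendix D]{Co}. We assume (1) and prove (3). We may suppose that $X$ is not abelian. By Lemma \ref{lem:elementary}, every element of $\supp\mu$ is then an atom of $\mu$. Let $\Gamma^+$ be the semigroup with identity generated by $\supp\mu$.

We recall some results of \cite{CD1}, which are summarized in \cite[Section 2]{Co}. The group $\Gamma_\mu$ acts strongly irreducibly on a subspace $V\subset\NS(X)\otimes\R$ of signature $(1,r-1)$, with $r\geq3$. The future and the past of a random sequence $\omega$ determine independent isotropic classes $\xi,\eta\in V$ of unit mass, whose laws give no mass to proper subspaces. Almost surely, these classes contain unique closed positive currents $T_\xi^+$ and $T_\eta^-$, and both currents have continuous potentials. The fiber measure of $m$ over $\omega$ is $m_\omega=T_\xi^+\wedge T_\eta^-/\langle\xi,\eta\rangle$.

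Prescribing finitely many coordinates of $\omega$ shows the following.
\begin{itemize}
\item[$(*)$] For $h,h'\in\Gamma^+$, the law of $(h^*T_\xi^+,h'_*T_\eta^-)$, normalized to unit mass, is absolutely continuous with respect to that of $(T_\xi^+,T_\eta^-)$.
\end{itemize}

The fiber measures induced by a stationary measure depend only on the past. So there are probability measures $\nu_\eta$ such that, almost surely,
\begin{equation}\label{eq:past}
T_\xi^+\wedge T_\eta^-=\langle\xi,\eta\rangle\,\nu_\eta.
\end{equation}

\medskip\noindent\textbf{Step 1. The measure $\nu_\eta$ does not depend on $\eta$.}
Let $L^+$ and $L^-$ be infinite sequences of independent samples of $\xi$ and $\eta$. Almost surely, \eqref{eq:past} holds on $L^+\times L^-$, the set $L^-$ has no isolated point, and any $r$ elements of $L^+$, or of $L^-$, form a basis of $V$.

Moreover, a homogeneous polynomial vanishing on $L^+$, or on $L^-$, vanishes on the whole isotropic cone. Indeed, each sample is dense in the support of its law. By $(*)$, its Zariski closure in $\PP(V)$ is invariant under $\Gamma_\mu$. By strong irreducibility, the Zariski closure of the image of $\Gamma_\mu$ contains $\mathrm{SO}^0(1,r-1)$ \cite[Proposition 1]{BH}, and this group is transitive on isotropic lines.

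Let $\mathcal E$ be the real span of the currents $T_\xi^+$, $\xi\in L^+$. Then
\begin{equation}\label{eq:E}
R\wedge T_\eta^-=\langle[R],\eta\rangle\,\nu_\eta\qquad(R\in\mathcal E,\ \eta\in L^-).
\end{equation}
Choose a linear map $\bT\colon V\to\mathcal E$ with $[\bT(a)]=a$. For $\xi\in L^+$ and $\eta\in L^-$, there are continuous functions $u_\xi$ and $w_\eta$, unique up to constants, with
\[
dd^cu_\xi=T_\xi^+-\bT(\xi),\qquad dd^cw_\eta=T_\eta^--\bT(\eta).
\]
Define symmetric bilinear forms on $V$ by
\[
B_\eta(a,b)\coloneqq\int w_\eta\,\bT(a)\wedge\bT(b).
\]
Fix a non-isotropic $a_0\in V$, and choose the constant in $w_\eta$ so that $B_\eta(a_0,a_0)=0$.

\begin{claim}\label{claim:linear}
The map $\eta\mapsto B_\eta$ extends to a linear map on $V$.
\end{claim}

\begin{proof}
By \eqref{eq:E}, $dd^cu_\xi\wedge T_\eta^-=0$. Using \eqref{eq:ibp}, for distinct $\eta,\eta'\in L^-$ we get
\[
\int u_\xi\,T_{\eta'}^-\wedge T_\eta^-=\int u_\xi\,\bT(\eta')\wedge T_\eta^-+\int w_{\eta'}\,dd^cu_\xi\wedge T_\eta^-=\langle\eta,\eta'\rangle\,\nu_\eta(u_\xi).
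\]
The left side is symmetric in $\eta,\eta'$, and $\langle\eta,\eta'\rangle>0$. So $\nu_\eta(u_\xi)$ does not depend on $\eta$, and we normalize $u_\xi$ so that it is zero.

The positive measure $T_\xi^+\wedge T_\xi^+$ has mass $\langle\xi,\xi\rangle=0$, so it vanishes. Setting $R_\xi=T_\xi^++\bT(\xi)\in\mathcal E$, we obtain $\bT(\xi)\wedge\bT(\xi)=-dd^cu_\xi\wedge R_\xi$. Hence
\[
B_\eta(\xi,\xi)=-\int u_\xi\,\big(T_\eta^--\bT(\eta)\big)\wedge R_\xi=\int u_\xi\,\bT(\eta)\wedge R_\xi,
\]
by \eqref{eq:ibp}, \eqref{eq:E} and the normalization of $u_\xi$. The last expression is linear in $\eta$.

Now suppose $\sum c_j\eta_j=0$ with $\eta_j\in L^-$. The quadratic form $\sum c_jB_{\eta_j}$ vanishes on $L^+$, hence on the isotropic cone. It is therefore a multiple of the intersection form. It vanishes at $a_0$, so it is zero.
\end{proof}

\begin{claim}\label{claim:chi}
There is a linear form $\chi$ on $V$ with $\nu_{\eta'}(w_\eta)=\chi(\eta)$ for all $\eta,\eta'\in L^-$.
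\end{claim}

\begin{proof}
Using Claim \ref{claim:linear}, define an antisymmetric bilinear map $[\cdot,\cdot]\colon V\times V\to V$ by
\[
\langle[a,b],c\rangle=B_a(b,c)-B_b(a,c).
\]
For $\eta,\eta'\in L^-$ and $c\in V$,
\[
\int w_\eta\,dd^cw_{\eta'}\wedge\bT(c)=\langle c,\eta'\rangle\,\nu_{\eta'}(w_\eta)-B_\eta(\eta',c).
\]
The left side is symmetric in $\eta,\eta'$ by \eqref{eq:ibp}. Therefore
\begin{equation}\label{eq:bracket}
[\eta,\eta']=\nu_{\eta'}(w_\eta)\,\eta'-\nu_\eta(w_{\eta'})\,\eta.
\end{equation}
Thus the polynomial map $(a,b)\mapsto[a,b]\wedge a\wedge b\in\bigwedge^3V$ vanishes on $L^-\times L^-$, hence on all pairs of isotropic vectors. Every plane of signature $(1,1)$ is spanned by isotropic vectors, so the map vanishes on the open set of pairs spanning such a plane. It follows that $[a,b]\in\Span(a,b)$ for all $a,b$.

We now use an observation of Milnor \cite{Mi}. For $a\neq0$, the map $[a,\cdot]$ preserves every line of $V/\R a$, so it acts there by a scalar $\chi(a)$. This scalar equals $\operatorname{tr}[a,\cdot]/(r-1)$, so $\chi$ is linear. By \eqref{eq:bracket}, $\nu_{\eta'}(w_\eta)=\chi(\eta)$ whenever $\eta'\neq\eta$.

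Finally, let $\eta'\to\eta$ in $L^-\setminus\{\eta\}$. By uniqueness of the current in the class $\eta$, we have $T_{\eta'}^-\to T_\eta^-$. So $\nu_{\eta'}\to\nu_\eta$ by \eqref{eq:past}, and the identity also holds for $\eta'=\eta$.
\end{proof}

Take distinct $\eta_0,\dots,\eta_r\in L^-$. They satisfy a relation $\sum c_j\eta_j=0$, unique up to scale, in which every $c_j$ is nonzero. Set $v=\sum c_jw_{\eta_j}$. Then $dd^cv=\sum c_jT_{\eta_j}^-$, so for $\xi\in L^+$,
\begin{equation}\label{eq:v}
dd^cv\wedge T_\xi^+=\sum_jc_j\langle\xi,\eta_j\rangle\,\nu_{\eta_j}.
\end{equation}
By Claim \ref{claim:chi}, $\nu_{\eta_j}(v)=0$ for every $j$. Hence $\int v\,dd^cv\wedge T_\xi^+=0$. The Cauchy--Schwarz inequality for the semidefinite form in \eqref{eq:ibp} then gives $\int\varphi\,dd^cv\wedge T_\xi^+=0$ for every smooth $\varphi$.

Since $L^+$ spans $V$, \eqref{eq:v} yields $\sum c_j\nu_{\eta_j}(\varphi)\,\eta_j=0$. By uniqueness of the relation, the numbers $\nu_{\eta_j}(\varphi)$ are all equal. So independent samples give the same measure, and $\nu_\eta$ is almost surely equal to a fixed measure $\nu$. Because $(\omega_0)_*m_\omega$ is the fiber measure over the shift of $\omega$, the measure $\nu$ is $\Gamma_\mu$-invariant.

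\medskip\noindent\textbf{Step 2. A Kummer example in $\Gamma^+$.}
The semigroup $\Gamma^+$ contains a loxodromic element $f$. Indeed, $\lambda_\mu>0$, so there are $h_n\in\Gamma^+$ with $\|h_n^*\|\to\infty$ such that $h_n^*/\|h_n^*\|$ converges on $V$ to a map $P$ of rank one. By irreducibility, $h^*(\operatorname{image}P)\not\subset\ker P$ for some $h\in\Gamma^+$. The traces of $h^*h_n^*$ are then unbounded, so $h_nh$ is loxodromic for large $n$.

By Step 1 and $(*)$, for almost every $(\xi,\eta)$ the measure $h^*T_\xi^+\wedge(f^k)_*T_\eta^-$ is a multiple of $\nu$ for all $h\in\Gamma^+$ and $k\geq0$. As $k\to\infty$, the currents $\lambda_f^{-k}(f^k)_*T_\eta^-$ converge to a positive multiple of $T_f^-$. This holds because their classes do, and $T_f^-$ is unique in its class. Therefore
\begin{equation}\label{eq:mixed}
h^*T_\xi^+\wedge T_f^-\in\R\nu\qquad\text{for all }h\in\Gamma^+\text{ and almost every }\xi.
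\end{equation}
Taking $h=f^n$ and passing to the limit in the same way gives $m_f=\nu$.

Since $\nu$ is invariant, every conjugate of $f$ in $\Gamma_\mu$ has $\nu$ as its measure of maximal entropy. As $\Gamma_\mu$ is non-elementary, one of these conjugates shares no iterate with $f$. By Theorem \ref{thm:measure}, $f$ is affine for a Kummer structure $p\colon A\dashrightarrow X$.

\medskip\noindent\textbf{Step 3. The whole group is affine.}
Use the coordinates $(z,w)$ of Section \ref{sec:kummer}. For $h,\xi$ as in \eqref{eq:mixed}, write the current $R=p^*h^*T_\xi^+$ on $A$ as a constant form plus $dd^cu$. By \eqref{eq:mixed}, the measure $R\wedge i\,dw\wedge d\bar w$ is a multiple of Haar measure on the set where $p$ is a local biholomorphism. It gives no mass to the complement, because $R$ has continuous potentials off a finite set and a closed positive $(1,1)$-current has no mass at points.

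Hence $\partial_z\bar\partial_zu$ is constant, and so it is zero. The lines $\{w=\text{const}\}$ are dense in $A$, so $\partial_z\bar\partial_z$ annihilates no nontrivial character of $A$. By Fourier expansion $u$ is constant. Thus $R$ is a constant form.

Take generic $\xi\neq\xi'$ and set $S=T_\xi^++T_{\xi'}^+$. For every $h\in\Gamma^+$, the current $p^*h^*S$ is a constant semipositive form with nonzero square, hence a flat K\"ahler form. Any local lift of $h$ to $\C^2$ is an isometry from the flat metric $p^*h^*S$ to the flat metric $p^*S$, and is therefore affine. So $\Gamma^+$, and with it $\Gamma_\mu$, consists of affine automorphisms.\qed

\appendix

\section{Arithmetic equidistribution over $\C$}\label{app:arith}

In this section we prove Proposition \ref{prop:arith}. The strategy is the usual one for unlikely intersections in dynamics \cite{BD,DF,CD2}. The heights below are versions in families of Kawaguchi's canonical heights \cite{Ka}. To handle transcendental coefficients we add a height on the parameter space whose zeros are Zariski dense, an idea that goes back to Moriwaki \cite{Mo}.

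We use the theory of Yuan and Zhang \cite{YZ}. Let $\mathcal Y$ be an integral scheme, flat and quasi-projective over $\Z$. A \emph{model divisor} is an arithmetic $\Q$-divisor on a projective model of $\mathcal Y$. A \emph{boundary divisor} $\overline D_0$ is an effective model divisor with positive Green function whose support is the complement of $\mathcal Y$. Every model divisor that is trivial on $\mathcal Y$ lies between two multiples of $\overline D_0$.

A sequence of model divisors $\overline D_n$ with a common restriction to $\mathcal Y$ is \emph{Cauchy} if $\pm(\overline D_{n'}-\overline D_n)\leq\epsilon_n\overline D_0$ for $n'\geq n$, where $\epsilon_n\to0$. A Cauchy sequence of nef model divisors defines a nef adelic line bundle. Its height function and curvature current are the limits of those of the $\overline D_n$.

\begin{thm}[Yuan--Zhang {\cite[Theorems 5.3.3 and 5.4.3, Lemma 5.4.4]{YZ}}]\label{thm:YZ}
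Let $Y$ be a quasi-projective variety of dimension $N$ over a number field $k\subset\C$. Let $\overline L$ be a nef adelic line bundle on $Y$ such that $c_1(\overline L)^N$ is a nonzero measure on $Y(\C)$. Let $(y_n)$ be a sequence of points of $Y(\bar k)$ of height zero that is generic, meaning that each proper closed subset contains finitely many of its terms. Then the Galois orbits of the $y_n$ equidistribute in $Y(\C)$ to the probability measure proportional to $c_1(\overline L)^N$.
\end{thm}

\begin{proof}[Proof of Proposition \ref{prop:arith}]
Choose effective divisors $E_1,\dots,E_r$ forming a basis of $\Pic(X)\otimes\Q$, with $E_1$ a hyperplane section. Let $K\subset\C$ be a finitely generated field of definition for $X$, $f$, $g$, the $E_i$, and the linear equivalences that express the actions of $f$ and $g$ in this basis. Let $k=K\cap\overline\Q$, and let $d$ be the transcendence degree of $K$.

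Spread these data out to a smooth projective family $\pi\colon\mathcal X\to\mathcal B$ with fiberwise automorphisms $f,g$. Here $\mathcal B$ is affine, smooth over $\Z$, and has function field $K$. Its generic fiber $B$ over $\Z$ is a geometrically irreducible variety over $k$. After shrinking $\mathcal B$, a transcendence basis of $K$ defines an \'etale map $t\colon B\to\mathbb G_m^d$. Let $\mathcal Y=\mathcal X\setminus\bigcup E_i$, and let $Y$ be the corresponding variety over $k$.

\medskip\noindent\textbf{Step 1. Canonical line bundles.}
Extend each $E_i$ to a model divisor $\overline E_i$, taking for $\overline E_1$ the nef pull-back of a hyperplane with its Fubini--Study Green function. For $a=\sum a_iE_i\in\Pic(X)\otimes\Q$, put $\overline E(a)=\sum a_i\overline E_i$. Up to rational multiples of principal arithmetic divisors,
\[
f^*\overline E(a)\sim\overline E(f^*a)+\overline R(a),
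\]
where $\overline R(a)$ is linear in $a$ and trivial on $\mathcal X$.

Let $\overline D_{\mathcal B}$ be a boundary divisor of $\mathcal B$. Since $\pi$ is proper, $\pi^*\overline D_{\mathcal B}$ is a boundary divisor of $\mathcal X$. So $\pm\overline R(a)\leq C\|a\|\,\pi^*\overline D_{\mathcal B}$. Since $\pi\circ f=\pi$, the same bound holds for $(f^j)^*\overline R(a)$ for every $j$.

Let $d_n=\langle(f^n)^*E_1,E_1\rangle$, an integer asymptotic to a positive multiple of $\lambda_f^n$. By induction,
\[
\frac1{d_n}(f^n)^*\overline E_1\sim\overline D_n\coloneqq\overline E\Big(\frac{(f^n)^*E_1}{d_n}\Big)+\sum_{j=0}^{n-1}(f^j)^*\overline R\Big(\frac{(f^{n-1-j})^*E_1}{d_n}\Big).
\]
All the arguments of $\overline E$ and $\overline R$ converge as $n\to\infty$, and the argument of the $j$th summand is $O(\lambda_f^{-j})$ uniformly in $n$. So $(\overline D_n)$ is a Cauchy sequence of nef model divisors that are trivial on $\mathcal Y$. Let $\overline L_f$ be the sum of its limit and the analogous limit for $f^{-1}$.

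The bundle $\overline L_f$ is nef. Its height vanishes at every $f$-periodic point of $Y(\bar k)$, since the height of $y$ for $\overline D_n$ is $h_{\overline E_1}(f^ny)/d_n$. By the same formula, its curvature extends to a closed positive current $R_f$ with continuous potentials on the whole family over $B(\C)$. On each fiber $X_b$, this current is a positive combination of $T^+_{f_b}$ and $T^-_{f_b}$. Thus
\[
(R_f|_{X_b})^2=c_f\,m_{f_b},
\]
where $c_f>0$ is a cohomological constant. Define $\overline L_g$ and $R_g$ in the same way.

\medskip\noindent\textbf{Step 2. Points of height zero.}
Let $\overline H$ be the pull-back by $t\circ\pi$ of $\mathcal O_{\PP^d}(1)$, with the metric defined by $\max|x_i|$. It is nef, and its height vanishes above the torsion points of $\mathbb G_m^d$. Its curvature is $\pi^*\theta$, where $\theta$ has continuous potentials on $B(\C)$. The measure $\rho=\theta^d$ is nonzero and gives no mass to proper subvarieties. If $d=0$, we take $\overline H=0$ and $\rho$ a point mass.

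For $n\geq1$, consider the irreducible components of $\operatorname{Fix}(f^n)\cap\operatorname{Fix}(g^n)\cap Y$ that dominate $B$. By hypothesis, their union over all $n$ is Zariski dense in $Y$. In each such component, the algebraic points above torsion points of $\mathbb G_m^d$ are Zariski dense. So there is a generic sequence in $Y(\bar k)$ whose terms have height zero for $\overline L_f$, $\overline L_g$ and $\overline H$.

\medskip\noindent\textbf{Step 3. Equidistribution.}
For integers $q\geq1$, the measure $(R_f+q\,\pi^*\theta)^{d+2}$ is a polynomial in $q$ of degree $d$ whose coefficients are positive measures. They give no mass to the divisors $E_i$. The leading coefficient is a positive multiple of
\[
R_f^2\wedge\pi^*\theta^d=c_f\int m_{f_b}\,d\rho(b)\neq0.
\]
Apply Theorem \ref{thm:YZ} to the bundles $\overline L_f+q\overline H$ and $\overline L_g+q\overline H$, using the sequence from Step 2. All the resulting measures are multiples of one probability measure. The same is then true of the leading coefficients. Hence $\int m_{f_b}\,d\rho(b)$ and $\int m_{g_b}\,d\rho(b)$ are proportional, and $m_{f_b}=m_{g_b}$ for $\rho$-almost every $b$.

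Almost every $b$ lies in no proper subvariety defined over $k$. Such a point defines a field embedding $K\to\C$, which extends to an automorphism of $\C$. The triple $(X_b,f_b,g_b)$ is the corresponding conjugate of $(X,f,g)$.
\end{proof}

\end{document}
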